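\documentclass[11pt]{amsart}
\usepackage{amssymb}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{rem}[thm]{Remark}

\newcommand{\bk}{\Bbbk}
\newcommand{\CC}{\mathbb C}
\newcommand{\PP}{\mathbb P}
\newcommand{\Aff}{\mathbb A}
\newcommand{\Ga}{\mathbb G_{a}}
\newcommand{\DDD}{\mathcal D}
\newcommand{\FFF}{\mathcal F}
\newcommand{\name}[1]{\textsc{#1}}
\newcommand{\simto}{\xrightarrow{\sim}}
\renewcommand{\subset}{\subseteq}
\DeclareMathOperator{\Bir}{Bir}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\VF}{Vec}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\rk}{rk}
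\DeclareMathOperator{\tdeg}{tdeg}

\title{Free subgroups, birational maps, and first integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $X$ be an irreducible variety of dimension $n$ over an algebraically
closed field of characteristic zero, and let $G$ be a group of birational
maps of $X$ without non-abelian free subgroups. We attach to $G$ a space of
rational vector fields and study its first integrals.

If $G$ is connected, for instance generated by connected algebraic groups,
we prove that $G$ is solvable. This settles, in every dimension, the problem
of \name{Arzhantsev} and \name{Zaidenberg} on the \name{Tits} alternative for
groups generated by unipotent subgroups. For an arbitrary $G$ we find a
solvable normal subgroup of countable index and of derived length at most
$2n$. We deduce that every uncountable group of birational maps of a complex
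threefold is virtually solvable or contains a non-abelian free subgroup.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and main results}

This paper is about free subgroups in groups of birational maps. Throughout,
$X$ is an irreducible variety of dimension $n$ over an algebraically closed
field $\bk$ of characteristic zero. We say that a group satisfies the
\emph{Tits alternative} if it is virtually solvable or contains a non-abelian
free subgroup. Linear groups in characteristic zero have this property
\cite{Ti72}, and it is a well-known problem whether all subgroups of $\Bir(X)$
have it when $n\geq 3$. \name{Arzhantsev} and \name{Zaidenberg} \cite{AZ22}
raised the question for the groups of automorphisms of an affine variety which
are generated by finitely many copies of the additive group $\Ga$. We solve
their problem in all dimensions. For arbitrary subgroups of $\Bir(X)$ we prove
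the alternative up to a countable quotient.

Our starting point is an idea of \name{Grosshans} and \name{Kraft}
\cite{GK20}. They differentiate a semigroup of endomorphisms to obtain a space
of vector fields. For linear semigroups they show that these vector fields
determine the orbits, and that their first integrals are the functions on a
quotient. We carry this dictionary over to a subgroup $G\subset\Bir(X)$. The
algebraic families contained in $G$ define a space $\DDD_{G}$ of rational
vector fields and an identity component $G^{\circ}$. The first integrals of
$\DDD_{G}$ are the invariants of $G^{\circ}$, and their transcendence degree is
the codimension of a generic orbit of $G^{\circ}$
(Proposition~\ref{first-integrals.prop}).

The new step is to use first integrals a second time, for an auxiliary line
field. Suppose that $G$ is connected, has a dense orbit, and has no non-abelian
free subgroup. \name{Tits}' theorem, applied to a stabilizer, produces an
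invariant line field on a generically finite cover of $X$. If this line field
has non-constant first integrals, they define a quotient of smaller dimension.
If it has none, then the vector fields of $G$ span a finite-dimensional space
modulo the line field, and \name{Tits}' theorem applies again. In both cases
the second derived group of $G$ cannot have a dense orbit
(Proposition~\ref{dense-orbit.prop}). This gives our first main result: \emph{A
connected subgroup of $\Bir(X)$ is solvable or contains a non-abelian free
subgroup} (Theorem~\ref{connected.thm}). In particular, \emph{a group of
automorphisms of an affine variety which is generated by finitely many
unipotent algebraic groups is itself a unipotent algebraic group or contains a
non-abelian free subgroup} (Corollary~\ref{unipotent.cor}).

In Section~\ref{arbitrary.sec} we drop all assumptions of an algebraic or
topological nature. Our second main result reads: \emph{Every subgroup of
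$\Bir(X)$ contains a non-abelian free subgroup or a solvable normal subgroup of
countable index and of derived length at most $2n$} (Theorem~\ref{main.thm}).
The same theorem reduces the \name{Tits} alternative for uncountable groups to
varieties of smaller dimension. Hence \emph{every uncountable group of
birational maps of a complex threefold satisfies the Tits alternative}
(Corollary~\ref{threefold.cor}). This covers all uncountable subgroups of the
\name{Cremona} group $\Bir(\PP^{3}_{\CC})$ and of $\Aut(\CC^{3})$. We do not
settle the case of countable groups in dimension $n\geq 3$, see
Remark~\ref{countable.rem}.

The \name{Tits} alternative for subgroups of $\Aut(\CC^{2})$ is due to
\name{Lamy} \cite{La01}. For birational maps of complex surfaces it was proved
by \name{Cantat} \cite{Ca11} for finitely generated groups and by \name{Urech}
\cite{Ur21} in general. In dimension three it is known for the tame
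automorphisms of an affine quadric \cite{BFL14} and of affine space
\cite{LP22}. These proofs rest on actions on spaces of non-positive curvature.
\name{Arzhantsev} and \name{Zaidenberg} solved their problem for groups
generated by root subgroups on toric varieties \cite{AZ22} and for surfaces
\cite{AZ23}; we know of no earlier solution in general. Connected groups of
automorphisms go back to \name{Ramanujam} \cite{Ra64}. For groups already known
to be solvable, the bound $2n$ is due to \name{Regeta}, \name{Urech} and
\name{van Santen} \cite{RUS24}, and a solvable group generated by finitely many
unipotent groups is algebraic by a theorem of \name{Kraft} and
\name{Zaidenberg} \cite{KZ24}. What is new here is the solvability. Finally,
the fact that linear relations between symmetries of a foliation produce first
integrals is classical and goes back to \name{Lie}.

\section{Basic material}

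\subsection{Small groups}
We write $G'$, $G''$, $G^{(j)}$ for the derived subgroups of a group $G$, and
$F_{s}$ for the free group of rank $s$. We call $G$ \emph{small} if it has no
non-abelian free subgroup. Subgroups and quotients of small groups are small.
We will use that an extension of two virtually solvable groups is virtually
solvable, and the following result \cite[Theorem~1]{Ti72}.

\begin{thm}[\name{Tits}]\label{Tits.thm}
If $F$ is a field of characteristic zero, then every small subgroup of
$\GL_{m}(F)$ is virtually solvable.
\end{thm}

\subsection{Families of birational maps}
All varieties are irreducible, and ``general'' means ``in a dense open
subset''. We put $K:=\bk(X)$. Since $X$ can be replaced by a dense open subset,
we assume it to be smooth and affine whenever this is convenient. The next
definition is due to \name{Demazure} \cite{De70}, see also \cite{BF13}.

\begin{defn}
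A \emph{family} $(g_{a})_{a\in A}$ in $\Bir(X)$ consists of a variety $A$ and
an isomorphism
\[
\Phi\colon U\simto U',\qquad (a,x)\mapsto (a,g_{a}(x)),
\]
between open subsets of $A\times X$ which meet every fiber $\{a\}\times X$. The
maps $g_{a}\in\Bir(X)$ are its \emph{members}. We often denote the family by
$A$. It is a family \emph{in} a subgroup $G$ if all members belong to $G$. To
\emph{shrink} it means to replace $A$ by a dense open subset.
\end{defn}

Families can be pulled back along morphisms of parameter varieties, multiplied,
and inverted. Thus two families $(g_{a})_{a\in A}$ and $(h_{b})_{b\in B}$ have
a product $AB:=(g_{a}h_{b})$, parametrized by $A\times B$. For a word
$w\in F_{s}$ we obtain the family
\[
A^{w}:=\bigl(w(g_{a_{1}}g_{b_{1}}^{-1},\ldots,g_{a_{s}}g_{b_{s}}^{-1})\bigr),
\]
parametrized by $(A\times A)^{s}$. It does not change if all $g_{a}$ are
multiplied on the right by the same map. Note also that
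$\{a\in A\mid g_{a}=\id\}$ is closed, because its complement is the projection
of the open subset of $U$ where $g_{a}(x)\neq x$.

\begin{defn}
The \emph{identity component} $G^{\circ}$ of a subgroup $G\subset\Bir(X)$ is
the union of the families in $G$ which contain $\id$. The group $G$ is
\emph{connected} if $G=G^{\circ}$.
\end{defn}

A set of families is called \emph{directed} if any two of them are contained,
as subsets of $\Bir(X)$, in a third one.

\begin{lem}\label{connected.lem}
\leavevmode
\begin{enumerate}
\item $G^{\circ}$ is a connected normal subgroup of $G$, and every family in
$G$ lies in a single coset of $G^{\circ}$.
\item Let $G$ be connected and $j\geq 0$. The families $A^{w}$, where $A$ is a
family in $G$ containing $\id$, $s\geq1$ and $w\in F_{s}^{(j)}$, form a
directed set with union $G^{(j)}$. In particular, $G^{(j)}$ is connected.
\end{enumerate}
\end{lem}
\begin{proof}
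(1) Products, inverses and conjugates of families containing $\id$ contain
$\id$. If $(g_{a})$ is any family in $G$ and $b$ is fixed, then
$(g_{a}g_{b}^{-1})$ contains $\id$.

(2) Finitely many elements of $G$ lie in a common family containing $\id$,
namely in a product. So the union is $G^{(j)}$. If $u$ and $w$ are words in
disjoint sets of letters, then $(AB)^{uw}$ contains $A^{u}$ and $B^{w}$.
\end{proof}

\begin{exa}
A group generated by connected algebraic subgroups of $\Bir(X)$ is connected.
So is a subgroup $G$ which is closed and connected in the Zariski topology of
\cite{De70,BF13}. In fact, the inverse image of a closed subgroup $G$ in the
parameter variety of any family has finitely many irreducible components, and
each of them maps to one coset of $G^{\circ}$. Hence $G^{\circ}$ is open and
closed in $G$.
\end{exa}

\subsection{Vector fields and first integrals}
Let $\VF(X):=\Der_{\bk}(K)$ be the $K$-vector space of rational vector fields.
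The group $\Bir(X)$ acts on it by
$g_{*}\xi:=(g^{*})^{-1}\circ\xi\circ g^{*}$. Given a family $(g_{a})_{a\in A}$
and a tangent vector $v\in T_{a}A$, define $\xi_{v}=\xi_{v}^{g}\in\VF(X)$ by
\[
g_{a}^{*}(\xi_{v}f)=\partial_{v}(\Phi^{*}f)\quad\text{for } f\in K.
\]
Thus the value of $\xi_{v}$ at $g_{a}(x)$ is the derivative of
$b\mapsto g_{b}(x)$ in the direction $v$. We call the $\xi_{v}$ the
\emph{vector fields of the family}. For two families with the same parameter
variety the chain rule gives
\[\tag{$*$}
\xi_{v}^{gh}=\xi_{v}^{g}+(g_{a})_{*}\xi_{v}^{h},\qquad
\xi_{v}^{g^{-1}}=-(g_{a}^{-1})_{*}\xi_{v}^{g}.
\]
Moreover, all $\xi_{v}$ annihilate a function $f$ if and only if $g_{a}^{*}f$
does not depend on $a$.

Let $\Gamma_{A}\subset X\times X$ be the closure of the union of the graphs of
the members of $A$. It is irreducible, being the closure of an image of $U$.
The \emph{rank} of the family is
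\[
\rk A:=\dim\Gamma_{A}-n.
\]
It is the dimension of the image of $a\mapsto g_{a}(x)$ for a general $x$. By
generic smoothness it is also the dimension of the $K$-span of
$\{\xi_{v}\mid v\in T_{a}A\}$ for a general $a$. Shrinking $A$ changes neither
$\rk A$ nor $\rk A^{w}$.

\begin{defn}
For a subgroup $G\subset\Bir(X)$ let $\DDD_{G}\subset\VF(X)$ be the $\bk$-span
of the vector fields of all families in $G$. The field of \emph{first
integrals} of $G$ is
\[
\FFF_{G}:=\{f\in K\mid \xi f=0\text{ for all }\xi\in\DDD_{G}\},
\]
and we put $d(G):=\tdeg_{\FFF_{G}}K$.
\end{defn}

The following is our version of the dictionary of \cite{GK20}. Part (2) is a
form of \name{Rosenlicht}'s theorem; for groups of automorphisms compare
\cite{Po14}.

\begin{prop}\label{first-integrals.prop}
\leavevmode
\begin{enumerate}
\item We have $\FFF_{G}=K^{G^{\circ}}$, and this field is algebraically closed
in $K$.
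\item If $G$ is the union of a directed set of families, then $d(G)$ is the
maximal rank of these families.
\end{enumerate}
\end{prop}
\begin{proof}
(1) A function $f$ is a first integral if and only if $g_{a}^{*}f=g_{b}^{*}f$
for any two members of a family in $G$. This means that $f$ is fixed by
$G^{\circ}$. The field of constants of a set of derivations is algebraically
closed in $K$.

(2) The group $G$ is connected, so $\FFF_{G}=K^{G}$. Let $A$ be a family of
maximal rank $r$ in the directed set. Its vector fields are derivations over
$K^{G}$, hence $r\leq d(G)$.

For the converse, note that $\Gamma:=\Gamma_{A}$ contains $\Gamma_{B}$ for
every $B$ in the directed set, since all these varieties are irreducible. Thus
$\Gamma$ is the closure of the union of the graphs of all elements of $G$. It
contains the diagonal and is stable under $g\times\id$ for $g\in G$. Embed
$X\subset\Aff^{N}$, and let $I\subset K[t_{1},\ldots,t_{N}]$ be the ideal of
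the generic fiber of the first projection $\Gamma\to X$. This fiber has
dimension $r$. The ideal $I$ is stable under the action of $G$ on the
coefficients, and so its reduced \name{Gr\"obner} basis has coefficients in
$K^{G}$. The point $(t_{1}|_{X},\ldots,t_{N}|_{X})\in K^{N}$ is a zero of $I$,
because $\Gamma$ contains the diagonal. It therefore lies on an
$r$-dimensional variety defined over $K^{G}$. Its coordinates generate $K$,
hence $d(G)\leq r$.
\end{proof}

\subsection{Quotients and fibers}
Let $L\supseteq\bk$ be a subfield which is algebraically closed in $K$. After
replacing $X$ by an open subset, the inclusion $L\subset K$ is given by a
dominant morphism $q\colon X\to Y$ whose general fibers $X_{y}$ are
irreducible.

\begin{lem}\label{quotient-fiber.lem}
Let $(g_{a})_{a\in A}$ be a family.
\begin{enumerate}
\item Assume that $g_{a}^{*}L=L$ for all $a$. After shrinking $A$, the induced
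maps form a family in $\Bir(Y)$. Its vector fields are the restrictions to $L$
of those of $A$.
\item Assume that all $g_{a}$ fix $L$ pointwise, and let $w$ be a word. For a
general $y\in Y$ there is a dense open subset $A_{y}\subset A$ such that the
$g_{a}$ with $a\in A_{y}$ restrict to a family in $\Bir(X_{y})$. For this
family we have $\rk A_{y}=\rk A$ and $\rk A_{y}^{w}=\rk A^{w}$.
\end{enumerate}
In both cases the new family generates a quotient of a subgroup of
$\langle g_{a}\mid a\in A\rangle$.
\end{lem}
\begin{proof}
(1) For $f\in L$ the function $\Phi^{*}f$ is constant on the general fibers of
$A\times X\to A\times Y$. These are irreducible, and so $\Phi^{*}f$ comes from
$A\times Y$. The same holds for $\Phi^{-1}$. Thus $\Phi$ induces a birational
map of $A\times Y$ over $A$, and this is a family over a dense open subset
of $A$. The claim on vector fields follows from their definition.

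(2) For a general $y$ the set $A\times X_{y}$ meets $U$, and $\Phi$ maps
$U\cap(A\times X_{y})$ isomorphically onto $U'\cap(A\times X_{y})$. Let $A_{y}$
be the projection of this set. Now let $(h_{c})_{c\in C}$ be one of the
families $A$ and $A^{w}$. On a dense open subset of $C\times X$ all the
compositions occurring in $h_{c}(x)$ are given by $\Phi$ or $\Phi^{-1}$, and the
derivative of $c\mapsto h_{c}(x)$ has rank $\rk C$. This subset meets
$C\times X_{y}$ for a general $y$, which proves the claim on ranks.

The last statement is clear in case (1). In case (2), the $g_{a}$ with
$a\in A_{y}$ preserve the local ring of $X$ along $X_{y}$, and restriction is a
homomorphism on the group of all such maps.
\end{proof}

\section{Families with a dense orbit}

\subsection{Invariant line fields}
A \emph{line field} on $X$ is a one-dimensional subspace
$K\theta\subset\VF(X)$. Its first integrals are the functions $f\in K$ with
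$\theta f=0$.

\begin{lem}\label{line-field.lem}
Let $(g_{a})_{a\in A}$ be a family which generates a small group $G$, and
assume that $\rk A^{w}=n\geq1$ for some word $w$. Fix $a_{0}\in A$. Then there
is a dominant and generically finite morphism $p\colon Z\to X$ such that
$(g_{a}g_{a_{0}}^{-1})_{a\in A}$ lifts to a family in $\Bir(Z)$ which generates
a small group and preserves a line field on $Z$.
\end{lem}
\begin{proof}
Assume that $X$ is smooth, and write $A^{w}=(h_{c})_{c\in C}$. Choose $x\in X$
and a dense open subset $C'\subset C$ such that $\{x\}\times C'$ lies in the
domain of this family and $c\mapsto h_{c}(x)$ is dominant. Let $\PP\to X$ be
the bundle of tangent lines of $X$. Every $g\in\Bir(X)$ lifts to
$\tilde g\in\Bir(\PP)$, and families lift to families.

(a) Let $G_{x}$ be the group of those elements of $G$ which are local
isomorphisms at $x$ and fix $x$. Its image in $\GL(T_{x}X)$ is small, hence
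virtually solvable by Theorem~\ref{Tits.thm}. By the theorem of
\name{Lie}--\name{Kolchin} there is a line $\ell\subset T_{x}X$ with a finite
$G_{x}$-orbit. Put
\[
W:=\{\tilde g(\ell)\mid g\in G\text{ is a local isomorphism at }x\}\subset\PP.
\]
If two such elements $g,h$ satisfy $g(x)=h(x)$, then $h^{-1}g\in G_{x}$. So
$W\to X$ has finite fibers. Therefore, every constructible subset of $\PP$
contained in $W$ has dimension at most $n$.

(b) Let $Z_{1}$ be the closure of the image of the morphism $C'\to\PP$,
$c\mapsto\tilde h_{c}(\ell)$. It is irreducible and dominates $X$, and so it
has dimension $n$ by (a). Let $Z$ be the closure of the image of the rational
map $A\times Z_{1}\dashrightarrow\PP$, $(a,z)\mapsto\tilde g_{a}(z)$. This is
also the closure of the image of a dense open subset of $A\times C'$ under
$(a,c)\mapsto\tilde g_{a}\tilde h_{c}(\ell)$. Hence $Z$ is irreducible of
dimension at most $n$, again by (a).

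Since $Z_{1}$ dominates $X$, every $\tilde g_{a}$ maps a dense open subset of
$Z_{1}$ isomorphically into $Z$. Thus $\dim Z=n$, the projection
$p\colon Z\to X$ is dominant, and every $\tilde g_{a}$ induces a birational map
from $Z_{1}$ to $Z$. It follows that $(\tilde g_{a}\tilde g_{a_{0}}^{-1})$
restricts to a family in $\Bir(Z)$. The group it generates is a quotient of a
subgroup of $G$.

(c) The morphism $p$ is \'etale at a general point $z\in Z$, and $z$ is a line
in $T_{p(z)}X$. The lines $(dp_{z})^{-1}(z)\subset T_{z}Z$ form a line field on
$Z$. By construction, it is preserved by the lifted maps.
\end{proof}

\subsection{Line fields without first integrals}
The next lemma is the crucial one.

\begin{lem}\label{no-first-integral.lem}
Let $n\geq2$, and let $(g_{a})_{a\in A}$ be a family which generates a small
group $G$. Assume that $G$ preserves a line field $K\theta$ whose first
integrals are all constant. Then $\rk A^{w}<n$ for every $w\in F_{s}''$.
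\end{lem}
\begin{proof}
Suppose that $\rk A^{w}=n$. Put $M:=\VF(X)/K\theta$, and denote by $\bar\xi$
the class of $\xi$ in $M$. The formula $\nabla\bar\xi:=\overline{[\theta,\xi]}$
defines a $\bk$-linear map $\nabla\colon M\to M$ with
$\nabla(fe)=(\theta f)e+f\nabla e$ for $f\in K$ and $e\in M$. Its kernel $E$
depends only on the line $K\theta$. So $G$ acts linearly on the $\bk$-vector
space $E$.

(a) \emph{Elements of $E$ which are independent over $\bk$ are independent over
$K$.} Otherwise, take a shortest relation $e_{1}+\sum_{i>1}f_{i}e_{i}=0$ among
them. Applying $\nabla$ gives the shorter relation
$\sum_{i>1}(\theta f_{i})e_{i}=0$. Hence the $f_{i}$ are first integrals of
$\theta$. So they are constant, a contradiction.

(b) \emph{The image of $\DDD_{G}$ in $M$ lies in $E$.} Let $(h_{c})$ be a
family in $G$, and let $v$ be a tangent vector at $c_{0}$. Multiplying on the
right by $h_{c_{0}}^{-1}$ does not change $\xi_{v}$, so we can assume that
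$h_{c_{0}}=\id$. Then the derivative of $(h_{c})_{*}\theta$ in the direction
$v$ is $[\theta,\xi_{v}]$. All $(h_{c})_{*}\theta$ lie in $K\theta$, and so
does this derivative.

Since $\rk A^{w}=n$, the vector fields of $A^{w}$ span $\VF(X)$ over $K$. Thus
(a) and (b) give
\[
K\otimes_{\bk}E\simto M\quad\text{and}\quad\dim_{\bk}E=n-1\geq1.
\]

(c) Choose a basis of $E$. It is a $K$-basis of $M$, and the matrix
coefficients of $(g_{a})_{*}$ in this basis are rational functions on
$A\times X$. They are regular at the generic point of each fiber
$\{a\}\times X$ and constant on that fiber. Hence $a\mapsto(g_{a})_{*}$ is a
morphism $A\to\GL(E)$. Let $H\subset G$ be generated by the elements
$g_{a}g_{b}^{-1}$. Its image in $\GL(E)$ is generated by an irreducible
constructible set containing the identity, and so it is a closed connected
subgroup. This subgroup is small. By Theorem~\ref{Tits.thm} it is virtually
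solvable, hence solvable. So $H$ has an eigenvector $\lambda\neq0$ in the dual
space $E^{*}$, and $\lambda$ is fixed by $H'$.

(d) All families $A^{u}$, $u\in F_{s}$, are parametrized by $(A\times A)^{s}$.
Fix a tangent vector $v$ of this variety, and let $\xi_{v}^{u}$ be the
corresponding vector field of $A^{u}$. For $u\in F_{s}'$ the members of $A^{u}$
belong to $H'$ and thus fix $\lambda$. By $(*)$, the map
\[
F_{s}'\to(\bk,+),\qquad u\mapsto\lambda\bigl(\overline{\xi_{v}^{u}}\bigr),
\]
is a homomorphism. It therefore vanishes at $w\in F_{s}''$. So the images in
$M$ of all vector fields of $A^{w}$ lie in the hyperplane
$K\otimes\ker\lambda$. This contradicts $\rk A^{w}=n$.
\end{proof}

\subsection{The second derived group}

\begin{prop}\label{dense-orbit.prop}
Let $n\geq1$, and let $(g_{a})_{a\in A}$ be a family which generates a small
group. Then $\rk A^{w}<n$ for every $w\in F_{s}''$.
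\end{prop}
\begin{proof}
We use induction on $n$. For $n=1$ we can take $X$ smooth and projective. After
shrinking $A$, the map $a\mapsto g_{a}$ is a morphism to the algebraic group
$\Aut(X)$, and the $g_{a}g_{b}^{-1}$ generate a closed connected subgroup $H$.
Being small, $H$ is not isomorphic to $\PGL_{2}(\bk)$. All other connected
algebraic groups of automorphisms of a curve are metabelian. Hence $A^{w}$ has
the single member $\id$.

Now let $n\geq2$, and suppose that $\rk A^{w}=n$. Replace $X$ by the variety
$Z$ of Lemma~\ref{line-field.lem}, and $A$ by the lifted family. The new family
$A^{w}$ covers the old one, and so it still has rank $n$. Thus we can assume
that the $g_{a}$ preserve a line field $K\theta$. The field $L$ of its first
integrals is algebraically closed in $K$, different from $K$, and stable under
all $g_{a}$. By Lemma~\ref{no-first-integral.lem} we have $L\neq\bk$. So
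$L=\bk(Y)$ with $1\leq\dim Y<n$. By Lemma~\ref{quotient-fiber.lem}(1) we
obtain a family on $Y$ which generates a small group. Since $X$ dominates $Y$,
the family $A^{w}$ has rank $\dim Y$ on $Y$. This contradicts the induction
hypothesis.
\end{proof}

\begin{exa}
The proof tells us where to look for free subgroups. Let $\PGL_{2}(\bk)$ act on
$\PP^{2}$, the space of unordered pairs of points of $\PP^{1}$. A general
stabilizer is the normalizer of a torus. It is small and exchanges two tangent
lines. The resulting cover $Z$ is birational to $\PP^{1}\times\PP^{1}$, and the
line field is tangent to one of the rulings. Its first integrals define the
quotient $\PP^{1}$, and the free subgroups are detected there.
\end{exa}

\begin{exa}
An invariant line field need not have non-constant first integrals. For the
diagonal torus acting on $\Aff^{2}$ take
$\theta=x\frac{\partial}{\partial x}+\sqrt{2}\,y\frac{\partial}{\partial y}$.
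In this case the space $E$ from the proof of Lemma~\ref{no-first-integral.lem}
is spanned by the class of $x\frac{\partial}{\partial x}$.
\end{exa}

\section{Connected groups}

\subsection{The alternative}

\begin{thm}\label{connected.thm}
Let $G\subset\Bir(X)$ be a connected subgroup. Then $G$ contains a non-abelian
free subgroup, or $G$ is solvable of derived length at most $2d(G)\leq 2n$.
\end{thm}
\begin{proof}
Assume that $G$ is small, and put $r:=d(G)$. If $r=0$, then $K^{G}=K$ by
Proposition~\ref{first-integrals.prop}(1), and $G$ is trivial. The group $G''$
is again small and connected, and $d(G'')\leq r$. By induction, it suffices to
show that $d(G'')<r$ if $r\geq1$.

Suppose that $d(G'')=r$. By Lemma~\ref{connected.lem}(2) and
Proposition~\ref{first-integrals.prop}(2) there are a family $A$ in $G$ and a
word $w\in F_{s}''$ with $\rk A^{w}=r$. Apply
Lemma~\ref{quotient-fiber.lem}(2) to the field $L=\FFF_{G}$. A general fiber
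$X_{y}$ has dimension $r$ and carries a family $A_{y}$ which generates a small
group and satisfies $\rk A_{y}^{w}=r$. This contradicts
Proposition~\ref{dense-orbit.prop}.
\end{proof}

\subsection{Groups generated by unipotent groups}
We can now answer the question of \name{Arzhantsev} and \name{Zaidenberg}. We
use the following theorem from \cite{KZ24}: \emph{If $X$ is affine, then a
solvable subgroup of $\Aut(X)$ generated by finitely many unipotent algebraic
subgroups is a unipotent algebraic group.}

\begin{cor}\label{unipotent.cor}
Let $X$ be affine, and let $G\subset\Aut(X)$ be generated by finitely many
unipotent algebraic subgroups. Then $G$ is a unipotent algebraic group or
contains a non-abelian free subgroup. The second case occurs whenever $G$ acts
doubly transitively on an orbit of positive dimension.
\end{cor}
\begin{proof}
Unipotent groups are connected, and so $G$ is connected. If $G$ is small, then
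it is solvable by Theorem~\ref{connected.thm}, hence a unipotent algebraic
group. In particular, it is nilpotent, and its maximal subgroups have finite
index. But the stabilizers of a doubly transitive action on an infinite set are
maximal subgroups of infinite index.
\end{proof}

\section{Arbitrary groups}\label{arbitrary.sec}

\subsection{The subgroup fixing all first integrals}
The field $\FFF_{G}$ is stable under $G$, because $G^{\circ}$ is normal. We
want to show that for a small group $G$ the kernel of this action is virtually
solvable. We go through the derived series of $G^{\circ}$ one step at a time.

\begin{lem}\label{one-step.lem}
Let $H$ be a connected normal subgroup of $G\subset\Bir(X)$, and put $F:=K^{H}$
and $L:=K^{H'}$. Let $P$ be the group of automorphisms of $L$ induced by the
elements of $G$ which fix $F$ pointwise. Then there is a homomorphism
$P\to\GL_{m}(F)$ with abelian kernel.
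\end{lem}
\begin{proof}
The fields $F\subset L$ are $G$-stable and algebraically closed in $K$. The
image $\bar H$ of $H$ in $P$ is abelian and normal, with fixed field $F$. Let
$V$ be the $F$-vector space of those $F$-derivations of $L$ which commute with
$\bar H$. Elements of $V$ which are independent over $F$ are independent over
$L$: the coefficients of a shortest relation, with one coefficient equal to
$1$, are fixed by $\bar H$. So $V$ has finite dimension, and $P$ acts on it
$F$-linearly. Let $Q$ be the kernel of this representation.

(a) \emph{The vector fields of a family $(g_{a})$ in $H$ restrict to elements
of $V$.} For $f\in L$ and $h\in H$ we have $h^{*}g_{a}^{*}f=g_{a}^{*}h^{*}f$
for all $a$. Differentiating gives
\[
h^{*}g_{a}^{*}(\xi_{v}f)=g_{a}^{*}(\xi_{v}h^{*}f).
\]
Taking $h\in H'$ we see that $\xi_{v}f\in L$. For an arbitrary $h$ the formula
then says that $\xi_{v}$ commutes with $h^{*}$ on $L$.

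(b) \emph{$Q$ centralizes $\bar H$.} Let $z\in G$ represent an element of $Q$,
and let $(g_{a})$ be a family in $H$ containing $\id$. By $(*)$, the vector
fields of the family $(g_{a}^{-1}zg_{a}z^{-1})$ are
$(g_{a}^{-1})_{*}(z_{*}\xi_{v}-\xi_{v})$. They vanish on $L$ by (a). So all
members of this family act on $L$ in the same way, and one of them is $\id$.
Since $H$ is connected, the claim follows.

(c) \emph{$Q$ is abelian.} Write $F\subset L$ as $\bk(B)\subset\bk(Y)$. By
Proposition~\ref{first-integrals.prop}(2) there is a family in $H$ whose vector
fields span $\Der_{F}(K)$. By Lemma~\ref{quotient-fiber.lem}(1) it induces a
family $(g_{a})$ on $Y$ of rank $\tdeg_{F}L$. Let $z,z'\in Q$, and restrict
$z$, $z'$ and the family to a general fiber $S$ of $Y\to B$, using
Lemma~\ref{quotient-fiber.lem}(2). On $S$ the family has rank $\dim S$, and its
members commute with each other and with $z$ and $z'$.

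For a general $x\in S$ the maps $a\mapsto g_{a}(x)$ and
$b\mapsto g_{b}(z(x))$ are both dominant, and so their images meet. Thus there
are $a,b$ such that $u:=g_{a}^{-1}g_{b}z$ is a local isomorphism at $x$ and
fixes $x$. Since $u$ commutes with all $g_{c}$, it fixes $g_{c}(x)$ for a
general $c$. These points are dense in $S$, hence $u=\id$. So
$z=g_{b}^{-1}g_{a}$ on $S$, and this map commutes with $z'$. Since $S$ is a
general fiber, $z$ and $z'$ commute on $Y$.
\end{proof}

\begin{prop}\label{kernel.prop}
If $G\subset\Bir(X)$ is small, then the kernel of the action of $G$ on
$\FFF_{G}$ is virtually solvable.
\end{prop}
\begin{proof}
Let $H_{j}:=(G^{\circ})^{(j)}$, and let $N_{j}\subset G$ be the subgroup fixing
$K^{H_{j}}$ pointwise. The groups $H_{j}$ are connected and normal in $G$. The
kernel in question is $N_{0}$, and $N_{2n}$ is trivial by
Theorem~\ref{connected.thm}. The quotient $N_{j}/N_{j+1}$ is the group $P$ of
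Lemma~\ref{one-step.lem} for $H=H_{j}$. It is small, and so it is virtually
solvable by that lemma and Theorem~\ref{Tits.thm}.
\end{proof}

\subsection{Thick families}
An uncountable group need not contain any non-constant family. We will show
that it can be enlarged, without creating free subgroups, to a group which
does.

\begin{defn}
A subset of a variety $A$ is \emph{thick} if it is not contained in a countable
union of proper closed subsets. A family $(g_{a})_{a\in A}$ is
\emph{$G$-thick} if $\{a\in A\mid g_{a}\in G\}$ is thick in $A$. We denote by
$\widehat G\subset\Bir(X)$ the union of all $G$-thick families.
\end{defn}

\begin{lem}\label{thick.lem}
Let $G\subset\Bir(X)$ be a subgroup.
\begin{enumerate}
\item $\widehat G$ is a group containing $G$.
\item If $G$ is small, then so is $\widehat G$.
\item The subgroup $G\cap\widehat G^{\circ}$ has countable index in $G$.
\end{enumerate}
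\end{lem}
\begin{proof}
We first note that if $S\subset A$ and $T\subset B$ are thick, then so is
$S\times T$. In fact, let $Z_{1},Z_{2},\ldots$ be proper closed subsets of
$A\times B$. For each $i$, the points $a$ with $\{a\}\times B\subset Z_{i}$
form a proper closed subset of $A$. Choose $a\in S$ outside all these subsets,
and then $b\in T$ such that $(a,b)$ lies in no $Z_{i}$.

(1) Products and inverses of $G$-thick families are $G$-thick. Every element of
$G$ is a $G$-thick family, parametrized by a point.

(2) Suppose that members of two $G$-thick families $(g_{a})_{a\in A}$ and
$(h_{b})_{b\in B}$ freely generate a free group of rank two. Then, for every
non-trivial $w\in F_{2}$, the closed subset
$\{(a,b)\mid w(g_{a},h_{b})=\id\}$ of $A\times B$ is proper. By thickness there
is a point $(a,b)$ outside all these subsets with $g_{a},h_{b}\in G$. These two
elements generate a free subgroup of $G$ of rank two.

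(3) Any subset $S$ of a variety $A$ is covered by countably many closed
subvarieties $A_{i}$ such that $S\cap A_{i}$ is thick in $A_{i}$. This follows
by induction on $\dim A$: either $S$ is thick, or it lies in countably many
subvarieties of smaller dimension. Now $\Bir(X)$ is covered by countably many
families (Appendix, Lemma~\ref{countable.lem}). Hence $G$ is covered by
countably many $G$-thick families. Each of them is a family in $\widehat G$,
and so lies in a single coset of $\widehat G^{\circ}$.
\end{proof}

\begin{thm}\label{main.thm}
Let $G\subset\Bir(X)$ be a subgroup without non-abelian free subgroups.
\begin{enumerate}
\item $G$ has a solvable normal subgroup of countable index and of derived
length at most $2n$.
\item There is a $G$-equivariant dominant rational map $X\dashrightarrow Y$
such that the homomorphism $G\to\Bir(Y)$ has a countable image and a virtually
solvable kernel. If $G$ is uncountable, then $\dim Y<n$.
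\end{enumerate}
\end{thm}
\begin{proof}
By Lemma~\ref{thick.lem}, the group $\widehat G$ is small, and the normal
subgroup $R:=G\cap\widehat G^{\circ}$ has countable index in $G$. So (1)
follows from Theorem~\ref{connected.thm}, applied to $\widehat G^{\circ}$.

For (2), define $Y$ by $\bk(Y):=\FFF_{\widehat G}$. The group $R$ acts
trivially on $Y$, and so the image of $G$ is countable. The kernel is virtually
solvable by Proposition~\ref{kernel.prop}, applied to $\widehat G$. If $G$ is
uncountable, then $R$ is non-trivial and $\bk(Y)\neq K$. Since $\bk(Y)$ is
algebraically closed in $K$, we get $\dim Y<n$.
\end{proof}

\subsection{Threefolds}
Now let $\bk=\CC$. We use the following result: \emph{If $\dim Y\leq2$, then
every subgroup of $\Bir(Y)$ satisfies the Tits alternative.} For rational
surfaces this is the theorem of \name{Cantat} and \name{Urech}
\cite{Ca11,Ur21}. In all other cases $\Bir(Y)$ is obtained from linear groups
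and virtually abelian groups by extensions, so that Theorem~\ref{Tits.thm}
applies. To see this for a surface, use the ruling if it is ruled, and the
action on the cohomology of the minimal model if it is not.

\begin{cor}\label{threefold.cor}
Let $\bk=\CC$. A subgroup $G\subset\Bir(X)$ is virtually solvable or contains a
non-abelian free subgroup in each of the following cases.
\begin{enumerate}
\item $\dim X=3$, and $G$ is uncountable.
\item $\dim X=n$ is arbitrary, and $G$ contains a connected subgroup $H$ with
$d(H)\geq n-2$.
\end{enumerate}
\end{cor}
\begin{proof}
Assume that $G$ is small. In both cases $G$ acts birationally, with a virtually
solvable kernel, on a variety $Y$ of dimension at most two. In case (1) this is
Theorem~\ref{main.thm}(2). In case (2) it is Proposition~\ref{kernel.prop},
because $\FFF_{G}\subset\FFF_{H}$. The image of $G$ in $\Bir(Y)$ is small,
hence virtually solvable. Thus $G$ is virtually solvable.
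\end{proof}

\begin{exa}
The corollary applies to every subgroup of $\Aut(\CC^{3})$, tame or not, which
contains a non-trivial action of $\Ga$ or of $\CC^{*}$. It also applies to
every subgroup of the \name{Cremona} group $\Bir(\PP^{n}_{\CC})$ which contains
a torus of dimension $n-2$.
\end{exa}

\begin{rem}\label{countable.rem}
Over $\CC$ a countable group $G$ has $\DDD_{G}=0$, and our method says nothing
about it. This is the only obstacle to extending
Corollary~\ref{threefold.cor}(1) to higher dimensions. More precisely,
\emph{the Tits alternative holds for all uncountable groups in dimension at
most $n$ if and only if it holds for all countable groups in dimension at most
$n-1$.} One direction is Theorem~\ref{main.thm}(2). For the other, a
counterexample $\Lambda\subset\Bir(Y)$ gives the uncountable counterexample
$\Lambda\times\Ga\subset\Bir(Y\times\Aff^{1})$.
\end{rem}

\appendix
\section{Countably many families}

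The following fact is well known, see \cite{BF13} for $X=\PP^{n}$. We include a
short proof.

\begin{lem}\label{countable.lem}
The group $\Bir(X)$ is the union of countably many families.
\end{lem}
\begin{proof}
We can assume that $X\subset\Aff^{N}$ is closed. A tuple
$P=(P_{0},\ldots,P_{N})$ of polynomials of degree at most $e$ with
$P_{0}|_{X}\neq0$ defines the rational map
$g_{P}:=(P_{1}/P_{0},\ldots,P_{N}/P_{0})$ on $X$. Consider the pairs $(P,Q)$ of
such tuples with the following properties: $g_{P}$ and $g_{Q}$ map $X$ to $X$,
the functions $Q_{0}\circ g_{P}$ and $P_{0}\circ g_{Q}$ are non-zero on $X$,
and $g_{P}\circ g_{Q}=g_{Q}\circ g_{P}=\id$. After clearing denominators, each
condition says that certain polynomials of bounded degree do or do not vanish
identically on $X$. Their coefficients are polynomial in $(P,Q)$. So these
pairs form a locally closed subset of an affine space. Each of its irreducible
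components parametrizes a family, with
\[
U:=\{(P,Q,x)\mid P_{0}(x)\neq0\text{ and }Q_{0}(g_{P}(x))\neq0\}
\]
and with $U'$ defined in the same way after exchanging $P$ and $Q$. Every
birational map of $X$ occurs for some $e$.
\end{proof}

\begin{thebibliography}{BFL14}

\bibitem[AZ22]{AZ22}
I.~Arzhantsev and M.~Zaidenberg, \emph{Tits-type alternative for groups acting
on toric affine varieties}, Int. Math. Res. Not. IMRN (2022), no.~11,
8162--8195.

\bibitem[AZ23]{AZ23}
I.~Arzhantsev and M.~Zaidenberg, \emph{Tits-type alternative for certain groups
acting on algebraic surfaces}, Proc. Amer. Math. Soc. \textbf{151} (2023),
2813--2829.

\bibitem[BFL14]{BFL14}
C.~Bisi, J.-P.~Furter and S.~Lamy, \emph{The tame automorphism group of an
affine quadric threefold acting on a square complex}, J. \'Ec. polytech. Math.
\textbf{1} (2014), 161--223.

\bibitem[BF13]{BF13}
J.~Blanc and J.-P.~Furter, \emph{Topologies and structures of the Cremona
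groups}, Ann. of Math. (2) \textbf{178} (2013), 1173--1198.

\bibitem[Ca11]{Ca11}
S.~Cantat, \emph{Sur les groupes de transformations birationnelles des
surfaces}, Ann. of Math. (2) \textbf{174} (2011), 299--340.

\bibitem[De70]{De70}
M.~Demazure, \emph{Sous-groupes alg\'ebriques de rang maximum du groupe de
Cremona}, Ann. Sci. \'Ecole Norm. Sup. (4) \textbf{3} (1970), 507--588.

\bibitem[GK20]{GK20}
F.~Grosshans and H.~Kraft, \emph{Covariants, derivation-invariant subsets, and
first integrals}, \'Epijournal G\'eom. Alg\'ebrique \textbf{4} (2020), Art.~13.

\bibitem[KZ24]{KZ24}
H.~Kraft and M.~Zaidenberg, \emph{Algebraically generated groups and their Lie
algebras}, J. Lond. Math. Soc. (2) \textbf{109} (2024).

\bibitem[La01]{La01}
S.~Lamy, \emph{L'alternative de Tits pour $\Aut[\CC^{2}]$}, J. Algebra
\textbf{239} (2001), 413--437.

\bibitem[LP22]{LP22}
S.~Lamy and P.~Przytycki, \emph{Tits alternative for the 3-dimensional tame
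automorphism group}, preprint (2022).

\bibitem[Po14]{Po14}
V.~L.~Popov, \emph{On infinite dimensional algebraic transformation groups},
Transform. Groups \textbf{19} (2014), 549--568.

\bibitem[Ra64]{Ra64}
C.~P.~Ramanujam, \emph{A note on automorphism groups of algebraic varieties},
Math. Ann. \textbf{156} (1964), 25--33.

\bibitem[RUS24]{RUS24}
A.~Regeta, C.~Urech and I.~van Santen, \emph{Group theoretical
characterizations of rationality}, preprint (2024).

\bibitem[Ti72]{Ti72}
J.~Tits, \emph{Free subgroups in linear groups}, J. Algebra \textbf{20} (1972),
250--270.

\bibitem[Ur21]{Ur21}
C.~Urech, \emph{Subgroups of elliptic elements of the Cremona group}, J. Reine
Angew. Math. \textbf{770} (2021), 27--57.

\end{thebibliography}

\end{document}
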